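\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\pM}{\partial M}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\dd}{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title[Harmonic measure and visual measure]{A sharp curvature criterion for the absolute continuity of harmonic measure at infinity}
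\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a Cartan--Hadamard manifold of pinched negative curvature, with curvature tensor $R$. We show that harmonic measure and visual measure at infinity are mutually absolutely continuous on the set of directions along which the supremum of $|\nabla R|$ over unit balls is square integrable. A Carleson condition of arbitrary size yields the $A_\infty$ property. The result is sharp in every dimension: each monotone decay rate that is not square integrable is satisfied by a metric whose two measures are mutually singular. For Einstein metrics, integrability of the fourth power of the Weyl tensor suffices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, background, and main results}\label{Sintro}

Let $M$ be a smooth, complete, simply connected Riemannian manifold of dimension $n+1\ge2$, whose sectional curvatures satisfy
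\begin{equation}\label{pinch}
-b^2\le K\le -a^2<0 .
\end{equation}
Fix $o\in M$ and set $r:=d(o,\cdot)$. We identify the sphere at infinity $\pM$ with the unit sphere of $T_oM$, by means of the rays $\gamma_\xi(t):=\exp_o(t\xi)$. It carries two natural probability measures. The {\bf visual measure} $\nu$ is normalized Lebesgue measure. The {\bf harmonic measure} $\omega$ is the law of the limit point of Brownian motion started at $o$. We consider the problem of deciding from the curvature when these measures have the same null sets. No group action, and no model metric at infinity, is assumed.

Our hypotheses concern the function
\begin{equation}\label{betadef}
\beta(x):=\sup_{B(x,1)}|\nabla R| ,
\end{equation}
where $R$ is the curvature tensor. It vanishes identically exactly when $M$ is a symmetric space.

\begin{theorem}\label{Tmain}
Assume \eqref{pinch}. Then $\omega$ and $\nu$ are mutually absolutely continuous on the set
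\[
E:=\Big\{\xi\in\pM:\ \int_0^\infty\beta(\gamma_\xi(t))^2\,dt<\infty\Big\}.
\]
\end{theorem}

There is a scale invariant version, in which the part of surface balls is played by the shadows
\[
S(\xi,t):=\{\eta\in\pM:\ d(\gamma_\xi(t),\gamma_\eta(t))<1\},\qquad \xi\in\pM,\ t\ge0 .
\]

\begin{theorem}\label{TAinfty}
Assume \eqref{pinch}. Suppose that, for some $M_0<\infty$, we have $\beta\le M_0$ and
\begin{equation}\label{Carleson}
\int_{S(\xi,t)}\int_t^\infty\beta(\gamma_\eta(s))^2\,ds\,d\nu(\eta)\le M_0\,\nu(S(\xi,t)),\qquad \xi\in\pM,\ t\ge0 .
\end{equation}
Then $\omega\in A_\infty(\nu)$. That is, the two measures are doubling and mutually absolutely continuous, and $k:=d\omega/d\nu$ satisfies
\begin{equation}\label{RH}
\Big(\frac1{\nu(S)}\int_S k^q\,d\nu\Big)^{1/q}\le C\,\frac{\omega(S)}{\nu(S)}
\end{equation}
for every shadow $S$. Here $q>1$ and $C$ depend only on $n,a,b,M_0$.
\end{theorem}

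Neither $M_0$ nor $b/a-1$ needs to be small. In particular, Theorem \ref{TAinfty} applies whenever $|\nabla R|\le\eps(r)$, with $\eps$ nonincreasing and square integrable on $[0,\infty)$. No other monotone rate will do.

\begin{theorem}\label{Tsharp}
Let $n\ge1$, and let $\eps:[0,\infty)\to(0,1/2]$ be nonincreasing, with $\int_0^\infty\eps^2=\infty$. Then there is a complete metric on $\mathbb R^{n+1}$ such that
\[
|K+1|+|\nabla R|\le\eps(r),
\]
and such that $\omega$ and $\nu$ are mutually singular.
\end{theorem}

For Einstein metrics, the first order contribution of the curvature cancels, and slower decay is enough.

\begin{theorem}\label{TEinstein}
Assume \eqref{pinch}, and that $\Ric=-ng$. Let $W$ be the Weyl tensor, and set $w(x):=\sup_{B(x,2)}|W|$. Then $\omega$ and $\nu$ are mutually absolutely continuous on the set of $\xi$ for which $\int_0^\infty w(\gamma_\xi(t))^4\,dt<\infty$.
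\end{theorem}

\begin{remark}
The Fatou theorem of \cite{AS,An1} provides boundary limits $\omega$-almost everywhere. By Theorem \ref{Tmain}, a positive harmonic function therefore has a finite limit along $\gamma_\xi$ for Lebesgue almost every $\xi\in E$. In the setting of Theorem \ref{TAinfty}, with $p=q/(q-1)$, we have $L^p(\nu)\subset L^1(\omega)$. Each $f\in L^p(\nu)$ thus has a harmonic extension which tends to $f$ along almost every ray.
\end{remark}

We now describe the background. Anderson \cite{A} and Sullivan \cite{S} solved the Dirichlet problem at infinity under \eqref{pinch}. Anderson and Schoen \cite{AS} identified the Martin boundary with $\pM$ (see also Ancona \cite{An1}). If $M$ covers a closed surface, then $\omega$ and $\nu$ are equivalent only in constant curvature, by work of Katok \cite{Ka} and Ledrappier \cite{L}. The corresponding rigidity statement in higher dimensions is a conjecture going back to \cite{S}. Singularity for finitely supported random walks on cocompact Fuchsian groups has been proved recently in \cite{Be,KT}.

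In the absence of a group action, the general results are the two-sided H\"older bounds of Kifer and Ledrappier \cite{KL} and of Benoist and Hulin \cite{BH}, and the Poisson kernel estimates of \cite{BDP}. These hold in the singular examples as well. Absolute continuity can be approached by comparison with a model, for instance through Ancona's theorem \cite{An2} on operators whose difference decays at an {\em integrable} rate. Under our hypotheses the curvature need not even converge along a ray, and we know of no earlier curvature criterion at the square integrable level. The exponent $2$ is familiar from Euclidean domains, through the work of Carleson \cite{C} and of Fefferman, Kenig and Pipher \cite{FKP}.

Our criterion is sharp as a decay condition, but it is not necessary for an individual metric, since $\omega=\nu$ under rotational symmetry. In particular, we do not settle Sullivan's conjecture. We also do not know whether the exponent $4$ in Theorem \ref{TEinstein} is optimal.

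The proofs start from the observation that $\nu$ is an exit distribution for an operator $\Delta+\Bb\cdot\nabla$, whose drift is explicit and is controlled linearly by $\nabla R$. Drifts obeying a Carleson condition with large constant have been treated in Euclidean domains by Hofmann and Lewis \cite{HL}, Kenig and Pipher \cite{KP}, and Hofmann \cite{H}. Those theorems do not cover our setting, which includes perturbations of complex hyperbolic space. We compare the two operators through the logarithm of a positive solution, as in the variational formula of Donsker and Varadhan \cite{DV}. This is an analytic form of the entropy bound in Girsanov's theorem. To localize, we use a device from \cite[Section 5]{H}, related to arguments in \cite{FKP}: a pointwise bound for the conical square function of the drift, on a sawtooth region, controls its Green potential there.

\smallskip
\noindent{\bf Plan of the paper}.
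Section \ref{Snotation} collects notation and known facts. In Section \ref{Sdrift} we introduce the drift and prove the logarithmic inequality. Section \ref{Scurv} bounds the drift in terms of $\nabla R$. Theorems \ref{Tmain} and \ref{TEinstein} are proved in Section \ref{Ssaw}, Theorem \ref{TAinfty} in Section \ref{SAinfty}, and Theorem \ref{Tsharp} in Section \ref{Sexample}.

\section{Notation, and known facts about geodesics and harmonic measure}\label{Snotation}

\begin{list}{$\bullet$}{\leftmargin=0.4cm \itemsep=0.15cm}
\item Unless we say otherwise, positive constants $c,C$, and those implicit in $\lesssim$ and $\approx$, depend only on $n,a,b$. Integrals over subsets of $M$ are taken with respect to volume.

\item For $x=\gamma_\xi(t)$ with $t>0$, we write $\theta(x):=\xi$. A function on $M\setminus\{o\}$ is also regarded as a function of $(\xi,t)$.

\item The volume element is $J\,dt\,d\nu$. The mean curvature of the spheres about $o$ is $H:=\Delta r=\partial_t\log J$.

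\item We set $D_t(\xi,\eta):=d(\gamma_\xi(t),\gamma_\eta(t))$ and $S_\delta(\xi,t):=\{\eta: D_t(\xi,\eta)<\delta\}$, so that $S=S_1$.

\item Brownian motion $X$ has generator $\Delta$, and $G$ is its Green function. Harmonic measure with pole $x$ is $\omega^x$, so that $\omega=\omega^o$.

\item We set $\T f(t):=\int_0^te^{-a(t-s)}f(s)\,ds$. This operator is bounded on every $L^p(0,\infty)$, $1\le p\le\infty$.
\end{list}

\subsection{Comparison geometry}
By \eqref{pinch}, we have $|R|\le C$, and
\begin{equation}\label{hess}
a\coth(ar)\le\nabla^2r\le b\coth(br)\quad\text{on }(\nabla r)^\perp .
\end{equation}
Thus $H\approx1$ on $\{r\ge1\}$. If $Z$ is a normal Jacobi field along a ray, with $Z(0)=0$ and $|Z'(0)|=1$, then
\begin{equation}\label{jacobi}
|Z(t)|\ge a^{-1}\sinh(at),\qquad |Z(s)|\le e^{-a(t-s)}|Z(t)|,\quad 0\le s\le t .
\end{equation}
Monotonicity of comparison angles shows that $\sinh(aD_t/2)/\sinh(at)$ is nondecreasing in $t$. Hence, for $\xi\neq\eta$, the distance $D_t(\xi,\eta)$ increases strictly to infinity. Moreover, there is $L=L(a)$ such that
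\begin{equation}\label{diverge}
D_t(\xi,\eta)\le2\ \text{ and }\ 0\le s\le t-L\quad\implies\quad D_s(\xi,\eta)\le\tfrac14D_t(\xi,\eta).
\end{equation}
Spherical caps of unit size have area of order one:
\begin{equation}\label{cap}
\int_{S(\xi,t)}J(\gamma_\eta(t))\,d\nu(\eta)\approx1,\qquad t\ge2 .
\end{equation}
Indeed, since $H\approx1$, this integral is comparable to the volume of $\{\gamma_\eta(s):\eta\in S(\xi,t),\ |s-t|<1/4\}$. That set lies between the balls of radii $1/4$ and $2$ about $\gamma_\xi(t)$.

\subsection{Potential theory}
We shall use the following results.

\begin{list}{}{\leftmargin=1.1cm \labelwidth=0.9cm \itemsep=0.1cm}
\item[(P1)] \cite{A,S} Brownian motion has infinite lifetime and converges almost surely to a point $X_\infty\in\pM$. For $f\in C(\pM)$, the harmonic function $x\mapsto\int f\,d\omega^x$ extends continuously to $\pM$, with boundary values $f$.

\item[(P2)] \cite{CY} Harnack's inequality holds uniformly on balls of bounded radius. Also, by comparison with constant curvature, $G(x,y)\le Ce^{-na\,d(x,y)}$ when $d(x,y)\ge1$.

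\item[(P3)] \cite{KL,BH} The set of endpoints of a closed cone with vertex $x$ and angle $\vt>0$ has $\omega^x$-measure at least $c(n,a,b,\vt)>0$.

\item[(P4)] \cite{AS,An1} One has $d\omega^x/d\omega(\eta)=\lim_{z\to\eta}G(x,z)/G(o,z)$, and this limit is a positive harmonic function of $x$. If $y$ lies on the segment $[o,z]$, at distance at least $1$ from both ends, then $G(o,z)\le C\,G(o,y)\,G(y,z)$.
\end{list}

\begin{lemma}\label{Lgreen}
Let $x=\gamma_\xi(t)$, with $t\ge2$, and let $A\subset\pM$ be a Borel set. Then
\begin{gather}
\omega^x(S_{1/8}(\xi,t))\ge c,\label{ample}\\
G(o,x)\,\omega^x(A)\le C\,\omega(A),\label{pole}\\
\omega(S_{1/8}(\xi,t))\approx\omega(S(\xi,t))\approx G(o,x).\label{cfms}
\end{gather}
Moreover, let $f\ge0$ be lower semicontinuous on $\{r\ge2\}$, and set $f^\sharp(\eta,t):=\sup\{f(\gamma_\zeta(t)):\zeta\in S_{1/8}(\eta,t)\}$. Then
\begin{equation}\label{potential}
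\int_{\{r\ge2\}}G(o,\cdot)\,f\le C\sup_{\eta\in\pM}\int_2^\infty f^\sharp(\eta,t)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $z$ lie in the cone with vertex $x$, axis $\nabla r(x)$ and angle $\vt$. The triangle $oxz$ has angle at least $\pi-\vt$ at $x$. By comparison with curvature $-a^2$, we get $d(x,[o,z])\le h$, where $\cosh(ah)\cos(\vt/2)=1$. Letting $z$ tend to a point $\eta\in\pM$ gives $D_t(\xi,\eta)\le2h$. For small $\vt$ this is less than $1/8$, and (P3) yields \eqref{ample}.

By (P2), we have $G(z,x)\,\omega^x(A)\le C\omega^z(A)$ for $z\in\partial B(x,1)$. Since $G(\cdot,x)$ vanishes at infinity, the maximum principle gives \eqref{pole}.

Together, \eqref{ample} and \eqref{pole} show that $G(o,x)\lesssim\omega(S_{1/8}(\xi,t))$. Conversely, let $\eta\in S(\xi,t)$, and apply (P4) with $y=\gamma_\eta(t)$ and with $z\to\eta$ along $\gamma_\eta$. By Harnack's inequality, $d\omega^x/d\omega(\eta)\gtrsim1/G(o,x)$. Integration over $S(\xi,t)$ completes the proof of \eqref{cfms}.

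By \eqref{cfms} and Fubini's theorem, the left side of \eqref{potential} is at most a constant times
\[
\int_{\pM}\int_2^\infty\int_{S_{1/8}(\eta,t)}(fJ)(\gamma_\zeta(t))\,d\nu(\zeta)\,dt\,d\omega(\eta).
\]
The innermost integral is at most $Cf^\sharp(\eta,t)$, by \eqref{cap}.
\end{proof}

\section{Preliminaries: the drift attached to visual measure}\label{Sdrift}

On $M\setminus\{o\}$, let $Y:=\nabla\log J-H\nabla r$ be the part of $\nabla\log J$ tangent to the spheres about $o$. Define
\[
\rho:=\frac1{HJ},\qquad \Bb:=-Y-\frac{\nabla H}{H},\qquad \alpha:=|Y|+|\nabla H| .
\]
Then $|\Bb|\le C\alpha$, and
\begin{equation}\label{gradrho}
\nabla\rho=\rho\,\Bb-J^{-1}\nabla r .
\end{equation}
The field $J^{-1}\nabla r$ is divergence free, and its flux through each sphere about $o$ is $\nu$. Thus $\rho$ behaves like a Green function for $\Delta+\Bb\cdot\nabla$, with exit distribution $\nu$. The next two lemmas make use of this in the two directions that we need.

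\begin{lemma}\label{Lentropy}
Let $t_0\ge1$, and let $\psi:\{r\ge t_0\}\to[0,1]$ be locally Lipschitz and nonincreasing along each ray. Set
\[
\Sigma:=\{\xi:\psi(\gamma_\xi(t_0))>0\},\qquad
\mathcal E:=\int_{\pM}\int_{t_0}^\infty\big(\psi^2\alpha^2+|\nabla\psi|^2\big)\,dt\,d\nu .
\]
Let $x\in M$ be such that $d(x,\gamma_\xi(t_0))\le2$ for all $\xi\in\Sigma$. Let $F\subset\pM$ be compact, with $\psi(\gamma_\xi(t))=1$ for all $\xi\in F$ and $t\ge t_0$. Then, for every $m>\omega^x(F)$,
\begin{equation}\label{entropy}
\nu(F)\log(1+1/m)\le C\big(\nu(\Sigma)+\mathcal E\big).
\end{equation}
\end{lemma}

\begin{proof}
Choose a continuous $f\ge1_F$ with $\int f\,d\omega^x\le m$. Put $u(y):=1+m^{-1}\int f\,d\omega^y$ and $v:=\log u$. Then $v\ge0$ and $\Delta v=-|\nabla v|^2$. Since $u(x)\le2$, Harnack's inequality gives $v\le C$ on $\overline{B(x,3)}$.

Let $\chi$ be Lipschitz, with compact support in $\{r\ge1\}$. Multiply the equation for $v$ by $\chi^2\rho$, integrate by parts, and use \eqref{gradrho}. The result is
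\[
\int_M\chi^2J^{-1}\partial_tv=\int_M\rho\Big((\chi\Bb+2\nabla\chi)\cdot\chi\nabla v-\chi^2|\nabla v|^2\Big)\le\frac14\int_M\rho\,|\chi\Bb+2\nabla\chi|^2 .
\]
In polar coordinates, after an integration by parts in $t$, this gives
\begin{equation}\label{star}
-\int_{\pM}\int_0^\infty v\,\partial_t(\chi^2)\,dt\,d\nu\le C\int_{\pM}\int_0^\infty\big(\chi^2\alpha^2+|\nabla\chi|^2\big)\,dt\,d\nu .
\end{equation}

For $T>t_0+1$, take $\chi=\chi_T(r)\psi$. Here $\chi_T$ equals $1$ on $[t_0+1,T]$, vanishes off $[t_0,T+1]$, and is linear on the two remaining intervals. The right side of \eqref{star} is at most $C(\nu(\Sigma)+\mathcal E)$. On the left, the term containing $\partial_t(\psi^2)$ is nonnegative. The term containing $(\chi_T^2)'$ contributes at least $-C\nu(\Sigma)$ over $[t_0,t_0+1]$, and its integrand is nonnegative over $[T,T+1]$. Therefore
\[
\int_F\int_T^{T+1}v\,|(\chi_T^2)'|\,dt\,d\nu\le C\big(\nu(\Sigma)+\mathcal E\big).
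\]
By (P1), $\lim_{t\to\infty}v(\gamma_\xi(t))\ge\log(1+1/m)$ for $\xi\in F$. Fatou's lemma now gives \eqref{entropy}.
\end{proof}

For the other direction, we modify $\Bb$ near $o$ and near a large sphere, so that the exit distribution on that sphere is exactly $\nu$.

\begin{lemma}\label{Lexit}
There are a smooth probability density $p$ supported in $\overline{B(o,1)}$ and, for each $T\ge3$, a smooth vector field $\Bb_T$ on $\overline{B(o,T)}$, with the following properties.
\begin{enumerate}
\item On $B(o,1)$, the field $\Bb_T$ does not depend on $T$. On $\{1\le r\le T\}$, we have $|\Bb_T|\le C\alpha+C1_{\{r>T-1\}}$.
\item If $u$ is smooth on $\overline{B(o,T)}$ and $\Delta u+\Bb_T\cdot\nabla u=0$, then
\[
\int_Mu\,p=\int_{\pM}u(\gamma_\xi(T))\,d\nu(\xi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing function $\kappa$, with $\kappa=0$ on $(-\infty,1/2]$ and $\kappa=1$ on $[1,\infty)$. Set $V:=\kappa(r)J^{-1}\nabla r$ and $p:=\dv V=\kappa'(r)/J$. With $\kappa_T:=\kappa(r-T+3/2)$, put
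\[
m:=\frac{1-\kappa_T}{H}+\kappa_T\,(T-r).
\]
Let $\rho_T:=m/J$ on $\{1\le r\le T\}$, and $\rho_T:=\kappa(r)\rho+1-\kappa(r)$ on $B(o,1)$. This function is smooth, is positive in $B(o,T)$, and vanishes on the boundary. Define $\Bb_T:=(\nabla\rho_T+V)/\rho_T$. For $1\le r<T$,
\[
\Bb_T=\frac{\nabla m+\nabla r}{m}-H\nabla r-Y .
\]
For $r\le T-1$, this equals $\Bb$. For $r\ge T-1/2$, the first term vanishes, so $\Bb_T$ is smooth up to the boundary. In between, $m\ge c$ and $|\nabla m|\le C(1+|\nabla H|)$. This proves (1).

For (2), integrate by parts twice:
\[
0=\int_{B(o,T)}\rho_T(\Delta u+\Bb_T\cdot\nabla u)=\int_{B(o,T)}V\cdot\nabla u=\int_{\pM}u(\gamma_\xi(T))\,d\nu-\int_Mu\,p .\qedhere
\]
\end{proof}

\section{Two lemmas on curvature}\label{Scurv}

Our aim here is a bound for $\alpha$ that is linear in
\[
\beta_0(x):=\sup_{B(x,1/2)}|\nabla R| .
\]
The difficulty is that parallel frames along neighboring rays rotate against each other at a rate of order one, even in a symmetric space. The first lemma shows that this rotation almost preserves $R$.

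Both proofs use the same setting. Let $x\in M$, and let $v(\vt)$ be a curve of unit vectors in $T_xM$, with $|v'|=1$. Along the map $(t,\vt)\mapsto\exp_x(tv(\vt))$, identify the tangent spaces with $T_xM$ by parallel transport in $t$. Let $\sR(t,\vt)$ represent $R$. Let $Z(t,\vt)$ represent the $\vt$-derivative of the map, which is a Jacobi field as in \eqref{jacobi}. Covariant differentiation becomes $\nabla_t=\partial_t$ and $\nabla_\vt=\partial_\vt+\Gamma$, with $\Gamma=0$ at $t=0$. Since $[\nabla_t,\nabla_\vt]=\sR(v,Z)$, we have
\begin{equation}\label{gauge}
\Gamma(t)=\int_0^t\sR(s)(v,Z(s))\,ds,\qquad
\partial_t\sR=\nabla_vR,\qquad
\partial_\vt\sR=\nabla_ZR-\Gamma\cdot\sR .
\end{equation}
The dot denotes the action of a skew endomorphism on tensors, as a derivation.

\begin{lemma}\label{Lholonomy}
For $e_1,e_2\in T_xM$, we have $|R(e_1,e_2)\cdot R|\le C\beta_0(x)\,|e_1|\,|e_2|$.
\end{lemma}

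\begin{proof}
Let $Q$ be the maximum of the left side over unit vectors. By antisymmetry, it is attained at an orthonormal pair $e_1,e_2$. Take $v=e_1\cos\vt+e_2\sin\vt$. For $t<1/2$, we have $\sR=R_x+O(\beta_0(x))$, and the Jacobi equation gives $Z=tv'+O(t^3)$. Since $R_x(v,v')=R_x(e_1,e_2)$,
\begin{align*}
\Gamma(t)\cdot\sR(t)&=\int_0^tR_x(v,Z(s))\cdot R_x\,ds+O(\beta_0(x))\\
&=\tfrac12t^2\,R_x(e_1,e_2)\cdot R_x+O(t^4Q)+O(\beta_0(x)).
\end{align*}
Integrate the last identity of \eqref{gauge} over $0\le\vt\le2\pi$. Its left side has integral zero, and so
\[
\pi t^2Q\le Ct^4Q+C\beta_0(x).
\]
The lemma follows on fixing a small $t$, depending only on $n$ and $b$.
\end{proof}

\begin{lemma}\label{Ldrift}
Along every ray from $o$, writing $\beta_0$ for its restriction to the ray, we have
\begin{equation}\label{alphabound}
\alpha(t)\le C\big(te^{-at}+\T\beta_0(t)+\T^2\beta_0(t)\big),\qquad t\ge1 .
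\end{equation}
\end{lemma}

\begin{proof}
Take $x=o$. In the formula for $\Gamma(t)\cdot\sR(t)$ given by \eqref{gauge}, replace $\sR(t)$ by $\sR(s)$ under the integral sign. The difference of these tensors has norm at most $\int_s^t\beta_0$. Lemma \ref{Lholonomy} and \eqref{jacobi} therefore give
\[
|\Gamma(t)\cdot\sR(t)|\lesssim|Z(t)|\int_0^te^{-a(t-s)}\Big(\beta_0(s)+\int_s^t\beta_0\Big)ds\lesssim|Z(t)|\,\T\beta_0(t).
\]
Hence the Jacobi operator $\sK:=\sR(\cdot,v)v$ satisfies
\begin{equation}\label{Kbound}
|\partial_t\sK|\lesssim\beta_0,\qquad|\partial_\vt\sK|\lesssim1+|Z|\,(\beta_0+\T\beta_0),
\end{equation}
where the term $1$ comes from differentiating $v$.

Let $\sU$ represent $\nabla^2r$, and let $P$ be the orthogonal projection onto $v^\perp$. Then $\sU$ is symmetric, $\sU v=0$, $\tr\sU=H$, and
\begin{equation}\label{riccati}
\partial_t\sU+\sU^2+\sK=0 .
\end{equation}
Set $\sA:=P(\partial_\vt\sU)P$. Differentiating $\langle\sU v,v\rangle=0$ shows that $\tr\sA=\partial_\vt H$. Differentiating \eqref{riccati} gives
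\begin{equation}\label{variation}
\partial_t\sA+\sU\sA+\sA\sU=-P(\partial_\vt\sK)P .
\end{equation}

The matrix $\sA$ stays bounded as $t\to0$. Indeed, $t\sU+v\otimes v$ represents the Hessian of $r^2/2$, so it is a smooth function of $tv$, while $P\,\partial_\vt(v\otimes v)P=0$. By \eqref{hess} and \eqref{variation}, the Hilbert--Schmidt norm satisfies
\[
\partial_t|\sA|\le-2a\coth(at)|\sA|+|\partial_\vt\sK| .
\]
Integrating from $0$, and using \eqref{Kbound} and \eqref{jacobi}, we obtain
\begin{equation}\label{Abound}
|\sA(t)|\le\int_0^te^{-2a(t-s)}|\partial_\vt\sK(s)|\,ds\lesssim1+|Z(t)|\,\T\beta_0(t).
\end{equation}
Since $\log(J/t^n)$ is a smooth function of $tv$, it follows that
\[
|\partial_\vt\log J(t)|=\Big|\int_0^t\tr\sA\,ds\Big|\lesssim t+|Z(t)|\,\T^2\beta_0(t).
\]
Divide the last two estimates by $|Z(t)|\gtrsim e^{at}$. As $v'$ varies, $Z(t)/|Z(t)|$ ranges over all unit vectors tangent to the sphere. This bounds $|Y|$ and the tangential part of $\nabla H$ as claimed.

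Finally, $\partial_t\sU$ solves \eqref{variation} with right side $-\partial_t\sK$, and $|\partial_t\sU(1)|\le C$ by \eqref{riccati}. Hence
\begin{equation}\label{Ubound}
|\partial_t\sU(t)|\lesssim e^{-at}+\T\beta_0(t),\qquad t\ge1,
\end{equation}
which bounds $\partial_tH$.
\end{proof}

\section{Proofs of Theorems \ref{Tmain} and \ref{TEinstein}: the sawtooth argument}\label{Ssaw}

For $t\ge1$, set
\[
\alpha_*(\xi,t):=\sup\{\alpha(\gamma_\eta(t)):\eta\in S_{1/2}(\xi,t)\}.
\]
Both theorems will be deduced from the following statement.

\begin{proposition}\label{Psaw}
Let $F\subset\pM$ be compact and nonempty, and suppose that
\[
N:=\sup_{\xi\in F}\int_1^\infty\alpha_*(\xi,t)^2\,dt<\infty .
\]
Then $\omega(F)=0$ if and only if $\nu(F)=0$.
\end{proposition}

\begin{proof}
Define $\delta(\gamma_\eta(t)):=\min_{\xi\in F}D_t(\xi,\eta)$. This function is $2$-Lipschitz on $M$, and is nondecreasing along each ray. Our sawtooth region is $\{\delta<1/4\}$. By \eqref{diverge}, each ray meets $\{1/8\le\delta\le1/4\}$ in a set of length at most $L$.

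We claim that, for {\em every} $\eta\in\pM$, and with the notation of Lemma \ref{Lgreen},
\begin{equation}\label{sawbound}
\int_{\{t\ge1:\ \delta(\gamma_\eta(t))\le3/8\}}\alpha^\sharp(\eta,t)^2\,dt\le N .
\end{equation}
Indeed, if $\delta(\gamma_\eta(T))\le3/8$, then some $\xi\in F$ satisfies $D_t(\xi,\eta)\le3/8$ for all $t\le T$. For these $t$ we have $S_{1/8}(\eta,t)\subset S_{1/2}(\xi,t)$, so the integral over $[1,T]$ is at most $N$. This proves the claim.

\smallskip
\noindent{\bf Step 1}: $\omega(F)=0$ implies $\nu(F)=0$.
Apply Lemma \ref{Lentropy} with $t_0=1$, $x=o$, and $\psi:=\min\{1,(2-8\delta)_+\}$. By the preceding observations, $\mathcal E\le N+256L$. If $\omega(F)=0$, we may let $m\to0$ in \eqref{entropy}, and we find that $\nu(F)=0$.

\smallskip
\noindent{\bf Step 2}: $\nu(F)=0$ implies $\omega(F)=0$.
Let $p$ and $\Bb_T$ be as in Lemma \ref{Lexit}, and start the Brownian motion $X$ with density $p$. Fix an integer $j\ge2$. Let $\sigma_j$ be the exit time of $X$ from the open set $\{\delta<1/4\}\cup B(o,j)$, and let $\tau_T$ be its exit time from $B(o,T)$.

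The expected total time spent in $B(o,j)$ is finite, and $\Bb_T$ is bounded there uniformly in $T$. On $\{r\ge2\}$, the expected occupation density of $X$ is at most $CG(o,\cdot)$, by Harnack's inequality. Hence
\begin{multline*}
\mathbb E\int_0^{\sigma_j\wedge\tau_T}|\Bb_T|^2(X_s)\,ds\\
\le C_j+C\int_{\{r\ge2,\ \delta<1/4\}}G(o,\cdot)\,\alpha^2+C\int_{\{T-1<r<T\}}G(o,\cdot),
\end{multline*}
with $C_j$ independent of $T$. We apply \eqref{potential} to both integrals. The second is at most $C$. The first is at most $CN$, by \eqref{sawbound}: if $\delta(\gamma_\zeta(t))<1/4$ for some $\zeta\in S_{1/8}(\eta,t)$, then $\delta(\gamma_\eta(t))\le3/8$. Thus the expectation is bounded by a number $N_j$ that does not depend on $T$.

Suppose that $\nu(F)=0$, and let $\Lambda>0$. Choose a smooth $f\ge1_F$ on $\pM$ with $\int f\,d\nu\le1/\Lambda$. Let $u$ solve $\Delta u+\Bb_T\cdot\nabla u=0$ in $B(o,T)$, with boundary values $1+\Lambda f\circ\theta$. Then $u$ is smooth up to the boundary, $u\ge1$, and $\int u\,p\le2$ by Lemma \ref{Lexit}. The function $v:=\log u\ge0$ satisfies
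\[
\Delta v=-\Bb_T\cdot\nabla v-|\nabla v|^2\le\tfrac14|\Bb_T|^2 .
\]
Dynkin's formula and Jensen's inequality now give
\[
\mathbb E\Big[1_{\{\sigma_j=\infty\}}\log\big(1+\Lambda f(\theta(X_{\tau_T}))\big)\Big]\le\mathbb E\,v(X_{\sigma_j\wedge\tau_T})\le\log2+\tfrac14N_j .
\]
Let $T\to\infty$, and then $\Lambda\to\infty$. We conclude that
\begin{equation}\label{null}
\mathbb P(\sigma_j=\infty,\ X_\infty\in F)=0\qquad\text{for every }j .
\end{equation}

It remains to check that paths converging to $F$ eventually stay in the sawtooth. The argument is a known one; compare \cite{M}. By martingale convergence, $\omega^{X_s}(F)\to1$ almost surely on $\{X_\infty\in F\}$. On the other hand, if $y=\gamma_\eta(t)$ with $t\ge2$ and $\delta(y)\ge1/4$, then $S_{1/8}(\eta,t)$ is disjoint from $F$. For such $y$, \eqref{ample} gives $\omega^y(F)\le1-c$. Hence, almost surely on $\{X_\infty\in F\}$, we have $\delta(X_s)<1/4$ for all large $s$, and so $\sigma_j=\infty$ for some $j$.

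By \eqref{null}, it follows that $\int\omega^x(F)\,p(x)\,dx=0$. Harnack's inequality then gives $\omega(F)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
If $\eta\in S_{1/2}(\xi,t)$, then $\beta_0(\gamma_\eta(s))\le\beta(\gamma_\xi(s))$ for all $s\le t$. Lemma \ref{Ldrift}, and the boundedness of $\T$ on $L^2$, therefore give
\[
\int_1^\infty\alpha_*(\xi,t)^2\,dt\lesssim1+\int_0^\infty\beta(\gamma_\xi(t))^2\,dt .
\]
Let $A\subset E$ be a Borel set which has positive measure for one of $\omega$ and $\nu$. By inner regularity, $A$ contains a compact set $F$, of positive measure for that same measure, on which the right side is bounded. By Proposition \ref{Psaw}, the other measure of $F$ is positive too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TEinstein}]
In this proof, constants may depend on $M$ and $o$. Here $a\le1$, and $W$ is the difference between $R$ and the tensor of constant curvature $-1$. The curvature equation of an Einstein metric \cite[Section 7]{Ha} takes the form $\Delta W=-2nW+W*W$, with a quadratic term $W*W$. We view this as a linear system for $W$ with bounded coefficients. Interior gradient estimates, which are uniform on an Einstein manifold of bounded geometry, give $\beta\le Cw$.

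Fix $\xi$, and set $h(s):=e^{-as}+\T(w\circ\gamma_\xi)(s)$. Let $\eta\in S_{1/2}(\xi,t)$. We use the notation of Lemma \ref{Ldrift} along $\gamma_\eta$, for times $1\le s\le t$. By \eqref{riccati}, the matrix $\sE:=\sU-P$ satisfies
\[
\partial_t\sE+(\sU+P)\sE=-(\sK+P),\qquad|\sK+P|\le C|W| .
\]
Combining this with \eqref{Abound} and \eqref{Ubound}, we obtain
\[
|\sE|+|\sA|/|Z|+|\partial_t\sU|\le Ch\qquad\text{on }[1,t].
\]
Since $\tr\sK=-n$ and $\sK v=0$, both $P(\partial_\vt\sK)P$ and $\partial_t\sK$ have trace zero. Taking traces in \eqref{variation}, and in its analogue for $\partial_t\sU$, we find that
\[
(\partial_t+2)\,\partial_\vt H=-2\tr(\sE\sA),\qquad(\partial_t+2)\,\partial_tH=-2\tr(\sE\,\partial_t\sU).
\]
Integration from time $1$, using \eqref{jacobi}, gives $|\nabla H|(s)\le Ce^{-as}+C\T(h^2)(s)$ on $[1,t]$. Since $\partial_t\partial_\vt\log J=\partial_\vt H$, one more integration bounds $|Y|$. Altogether,
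\[
\alpha_*(\xi,t)\le C\big(te^{-at}+\T(h^2)(t)+\T^2(h^2)(t)\big).
\]
Hence $\int_1^\infty\alpha_*(\xi,t)^2\,dt\le C+C\int_0^\infty w(\gamma_\xi(t))^4\,dt$. We conclude as in the previous proof.
\end{proof}

\section{Doubling, and the proof of Theorem \ref{TAinfty}}\label{SAinfty}

In this section, constants may also depend on $M_0$. For $\xi\ne\eta$, let $t(\xi,\eta)$ be the time at which $D_t(\xi,\eta)=1$. By \eqref{diverge}, the function $e^{-t(\xi,\eta)}$ is a quasi-metric on $\pM$. Its balls are exactly the shadows.

We shall use the following form of the theorem of Coifman and Fefferman \cite{CF}. Their stopping time proof applies in this generality when it is run on the dyadic cubes of \cite{HK}.

\begin{lemma}\label{LCF}
Let $\omega$ and $\nu$ be doubling Borel measures on a compact quasi-metric space. Suppose that for each $\eps>0$ there is $\delta>0$ such that, for every ball $S$ and every Borel set $F\subset S$,
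\[
\omega(F)\le\delta\,\omega(S)\quad\implies\quad\nu(F)\le\eps\,\nu(S).
\]
Then the measures are mutually absolutely continuous, and \eqref{RH} holds. The constants depend only on the quasi-metric constant, the doubling constants, and the function $\eps\mapsto\delta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{TAinfty}]
Since $\beta\le M_0$, Lemma \ref{Ldrift} gives $|\nabla\log J|\le C$ on $\{r\ge1\}$. By \eqref{cap},
\[
\nu(S(\xi,t))\approx1/J(\gamma_\xi(t)),\qquad t\ge2 .
\]
In particular $\nu(S(\xi,2))\approx1$, and $\nu$ is doubling. Similarly, \eqref{ample}, \eqref{cfms} and Harnack's inequality show that $\omega(S(\xi,2))\approx1$, and that $\omega$ is doubling.

Next, for $t_0\ge1$, split $\beta_0$ in \eqref{alphabound} into its parts before and after time $t_0$. The first part is bounded by $M_0$, so its contribution decays exponentially in $t-t_0$. Thus, along every ray,
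\begin{equation}\label{tail}
\int_{t_0}^\infty\alpha^2\,dt\le C+C\int_{t_0}^\infty\beta^2\,dt .
\end{equation}

Let $S=S(\xi,t_0)$, and let $F\subset S$ be compact. Suppose first that $t_0\ge2$. We apply Lemma \ref{Lentropy} with $x=\gamma_\xi(t_0)$ and
\[
\psi(\gamma_\eta(t)):=\min\{1,(2-D_{t_0}(\xi,\eta))_+\}.
\]
By \eqref{jacobi}, $|\nabla\psi|\le e^{-a(t-t_0)}$. By \eqref{diverge}, $\Sigma\subset S(\xi,(t_0-L)_+)$. Hence \eqref{tail}, \eqref{Carleson} and doubling give $\nu(\Sigma)+\mathcal E\le C\nu(S)$. Also, $\omega^x(F)\le C\omega(F)/\omega(S)$, by \eqref{pole} and \eqref{cfms}. If $\omega(F)\le\delta\,\omega(S)$, then \eqref{entropy} yields
\begin{equation}\label{final}
\nu(F)\le\frac{C}{\log(1+c/\delta)}\,\nu(S).
\end{equation}

If $t_0<2$, then $\nu(S)\approx\omega(S)\approx1$. In this case we obtain \eqref{final} by applying Lemma \ref{Lentropy} on $\{r\ge1\}$, with $x=o$ and $\psi\equiv1$.

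By inner regularity, \eqref{final} extends to Borel sets $F$. Lemma \ref{LCF} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{Tsharp}: the singular examples}\label{Sexample}

We change the hyperbolic metric conformally in two of its variables. This leaves the Green function with pole at $o$ unchanged, while it bends the geodesics in a way that we can prescribe. Constants in this section depend only on $n$ and on two fixed bump functions.

\subsection{The metric}
Write the hyperbolic metric in polar coordinates about $o$ as
\[
g_0=ds^2+\sinh^2s\,\big(d\vp^2+\sin^2\vp\;g_{\mathbb S^{n-1}}\big),\qquad0<\vp<\pi .
\]
When $n=1$, the sphere $\mathbb S^0$ consists of two points and the last term is absent.

Let $\ell\ge4$ be a power of $2$, to be chosen later, and set $s_k:=k\log\ell$. Let $\dd_k$ be the partition of $[0,\pi]$ into $\ell^k$ closed intervals of equal length. We call all of these except the first and the last {\em inner}. Fix $h,\kappa\in C_c^\infty(0,1)$, with $h'(1/2)=1$, $\kappa\ge0$ and $\kappa\not\equiv0$. On each inner interval of $\dd_k$, let $h_k(\vp):=h(y)$, where $y\in[0,1]$ is the increasing affine coordinate. Let $h_k:=0$ on the other two intervals.

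For a small constant $c_0>0$, put $\eps_k:=c_0\,\eps(s_k+2)$. Since $\eps$ is monotone, $\sum\eps_k^2=\infty$. Define
\[
\Psi:=\sum_{k\ge1}\eps_k\,\kappa(s-s_k)\,h_k(\vp),\qquad
\lambda:=|d(s+\Psi)|^2_{g_0}=(1+\Psi_s)^2+\frac{\Psi_\vp^2}{\sinh^2s},
\]
and
\begin{equation}\label{metric}
g:=\lambda\,\big(ds^2+\sinh^2s\,d\vp^2\big)+\sinh^2s\,\sin^2\vp\;g_{\mathbb S^{n-1}} .
\end{equation}

The $k$th term of $\Psi$ is supported in the shell $s_k\le s\le s_k+1$, and these shells are disjoint. On its support, $\sinh s\approx\ell^k$ and $\sinh s\,\sin\vp\ge c$. The latter inequality says that the support stays at a definite distance from the axis. Consequently, the $g_0$-covariant derivatives of $s$ and of $\ell^k\vp$, of orders $1$ to $4$, are bounded there, uniformly in $k$ and $\ell$.

It follows that $g-g_0$ and its first three covariant derivatives are $O(\eps_k)$ in the $k$th shell, and vanish outside the shells. For small $c_0$, the metric $g$ is therefore smooth and complete, and $|K+1|+|\nabla R|\le\eps(s_k+2)$ in the $k$th shell. In particular, \eqref{pinch} holds.

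The function $s+\Psi$ has unit $g$-gradient, and it equals $s$ near $o$. Its gradient lines are thus the rays from $o$, and $r=s+\Psi$. Since $r\le s_k+2$ in the $k$th shell, we have $|K+1|+|\nabla R|\le\eps(r)$ everywhere.

\subsection{The rays}
Along a ray, $d\vp/ds=\Psi_\vp/((1+\Psi_s)\sinh^2s)$. Crossing the $k$th shell therefore changes $\vp$ by a diffeomorphism $f_k$ of $[0,\pi]$, which maps each interval of $\dd_k$ onto itself. On an inner interval, with $\sigma=s-s_k$, the equation reads
\[
\frac{dy}{d\sigma}=\frac{\ell^{2k}}{\pi^2\sinh^2(s_k+\sigma)}\cdot\frac{\eps_k\,\kappa(\sigma)\,h'(y)}{1+\eps_k\,\kappa'(\sigma)\,h(y)} .
\]
The first factor is comparable to $1$. For small $c_0$, the inverse $e_k:=f_k^{-1}$ thus satisfies
\begin{equation}\label{ek}
0<e_k'\le2,\qquad|(\log e_k')'|\le C\eps_k\ell^k,\qquad\Big|\frac{|e_k(I^-)|}{|I|}-\frac12\Big|\ge c_1\eps_k .
\end{equation}
Here $I\in\dd_k$ is any inner interval, and $I^-$ is its left half. The constants do not depend on $\ell$.

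The maps $f_k\circ\dots\circ f_1$ converge uniformly to a continuous map $f$. Hence $\vp$ extends continuously to the sphere at infinity of $g$. Its boundary value at $\xi$ is $\Pi(\xi):=f(\vp(\xi))$, where $\vp(\xi)$ is the initial polar angle of $\gamma_\xi$. It suffices to prove that $\Pi_*\omega$ and $\Pi_*\nu$ are mutually singular.

\subsection{The two measures}
In \eqref{metric}, we have $g^{s\vp}=0$, and the product $\sqrt{\det g}\,g^{ss}$ does not depend on $\lambda$. The hyperbolic Green function of $\{s<T\}$ with pole $o$ depends only on $s$. It is therefore also the Green function for $g$, and it has the same boundary flux. So the coordinate $\vp$ of the Brownian exit point from $\{s<T\}$ has density proportional to $\sin^{n-1}\vp$. Letting $T\to\infty$, we see that $\Pi_*\omega$ has this same density.

On the other hand, $\Pi_*\nu\ll\mu$, where $\mu$ is the image of Lebesgue measure under $f$. We finish by showing that $\mu$ is singular.

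Set $E_k:=e_1\circ\dots\circ e_k$, with $E_0$ the identity. The intervals $E_{k-1}(I)$, for $I\in\dd_k$, tile $[0,\pi]$. They have length at most $\pi(2/\ell)^k$, and $f(E_{k-1}(I))\subset I$. Therefore $\mu$ has no atoms, and
\[
\mu(I)=|E_{k-1}(I)|,\qquad\mu(I^-)=|E_{k-1}(e_k(I^-))| .
\]
By \eqref{ek} and the chain rule, the oscillation of $\log E_{k-1}'$ on $I$ is at most $C\tilde\eps_k$, where $\tilde\eps_k:=\sum_{j<k}\eps_j(2/\ell)^{k-j}$. Hence, for inner $I\in\dd_k$,
\[
d(I):=\Big|\frac{\mu(I^-)}{\mu(I)}-\frac12\Big|\ge c_1\eps_k-C_1\tilde\eps_k ,
\]
with $C_1$ independent of $\ell$. By Young's inequality, for every $m$,
\[
\Big(\sum_{k\le m}\tilde\eps_k^{\,2}\Big)^{1/2}\le\frac2{\ell-2}\Big(\sum_{k\le m}\eps_k^2\Big)^{1/2}.
\]
Fix $\ell$ so large that $2C_1/(\ell-2)\le c_1/2$. For $\vp\in(0,\pi)$, an interval $I_k(\vp)\in\dd_k$ containing $\vp$ is inner once $k$ is large. Since $\sum\eps_k^2=\infty$, we conclude that
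\begin{equation}\label{divergent}
\sum_kd(I_k(\vp))^2=\infty,\qquad0<\vp<\pi .
\end{equation}

The ratios $\mu(I)/|I|$, over the dyadic subintervals of $[0,\pi]$, form a nonnegative martingale. It converges almost everywhere to the density of the absolutely continuous part of $\mu$. By Austin's theorem \cite{Au}, the increments of an $L^1$-bounded martingale are square summable almost everywhere. Among the increments at $\vp$ are numbers of absolute value
\[
2\,d(I_k(\vp))\,\frac{\mu(I_k(\vp))}{|I_k(\vp)|},\qquad k\ge1 .
\]
In view of \eqref{divergent}, the density must vanish almost everywhere. Thus $\mu$ is singular, and Theorem \ref{Tsharp} is proved. \qed

\begin{thebibliography}{FKP}

\bibitem[An1]{An1} A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary, {\it Ann. of Math.} {\bf 125} (1987), 495--536.

\bibitem[An2]{An2} A. Ancona, First eigenvalues and comparison of Green's functions for elliptic operators on manifolds or domains, {\it J. Anal. Math.} {\bf 72} (1997), 45--92.

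\bibitem[A]{A} M. T. Anderson, The Dirichlet problem at infinity for manifolds of negative curvature, {\it J. Differential Geom.} {\bf 18} (1983), 701--721.

\bibitem[AS]{AS} M. T. Anderson and R. Schoen, Positive harmonic functions on complete manifolds of negative curvature, {\it Ann. of Math.} {\bf 121} (1985), 429--461.

\bibitem[Au]{Au} D. G. Austin, A sample function property of martingales, {\it Ann. Math. Statist.} {\bf 37} (1966), 1396--1397.

\bibitem[Be]{Be} T. B\'enard, Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\mathbb R)$, arXiv:2609.17506.

\bibitem[BH]{BH} Y. Benoist and D. Hulin, Harmonic measures on negatively curved manifolds, {\it Ann. Inst. Fourier} {\bf 69} (2019), 2951--2971.

\bibitem[BDP]{BDP} K. Biswas, U. Dewan and A. Pal Choudhury, Estimates of the Poisson kernel on negatively curved Hadamard manifolds, arXiv:2408.06098.

\bibitem[C]{C} L. Carleson, On mappings, conformal at the boundary, {\it J. Analyse Math.} {\bf 19} (1967), 1--13.

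\bibitem[CY]{CY} S. Y. Cheng and S.-T. Yau, Differential equations on Riemannian manifolds and their geometric applications, {\it Comm. Pure Appl. Math.} {\bf 28} (1975), 333--354.

\bibitem[CF]{CF} R. Coifman and C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals, {\it Studia Math.} {\bf 51} (1974), 241--250.

\bibitem[DV]{DV} M. D. Donsker and S. R. S. Varadhan, On a variational formula for the principal eigenvalue for operators with maximum principle, {\it Proc. Nat. Acad. Sci. U.S.A.} {\bf 72} (1975), 780--783.

\bibitem[FKP]{FKP} R. Fefferman, C. Kenig and J. Pipher, The theory of weights and the Dirichlet problem for elliptic equations, {\it Ann. of Math.} {\bf 134} (1991), 65--124.

\bibitem[Ha]{Ha} R. S. Hamilton, Three-manifolds with positive Ricci curvature, {\it J. Differential Geom.} {\bf 17} (1982), 255--306.

\bibitem[H]{H} S. Hofmann, The Dirichlet problem for elliptic equations with singular drift terms, arXiv preprint, February 2025.

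\bibitem[HL]{HL} S. Hofmann and J. L. Lewis, The Dirichlet problem for parabolic operators with singular drift terms, {\it Mem. Amer. Math. Soc.} {\bf 151} (2001), no. 719.

\bibitem[HK]{HK} T. Hyt\"onen and A. Kairema, Systems of dyadic cubes in a doubling metric space, {\it Colloq. Math.} {\bf 126} (2012), 1--33.

\bibitem[Ka]{Ka} A. Katok, Four applications of conformal equivalence to geometry and dynamics, {\it Ergodic Theory Dynam. Systems} {\bf 8}$^*$ (1988), 139--152.

\bibitem[KP]{KP} C. Kenig and J. Pipher, The Dirichlet problem for elliptic equations with drift terms, {\it Publ. Mat.} {\bf 45} (2001), 199--217.

\bibitem[KL]{KL} Y. Kifer and F. Ledrappier, Hausdorff dimension of harmonic measures on negatively curved manifolds, {\it Trans. Amer. Math. Soc.} {\bf 318} (1990), 685--704.

\bibitem[KT]{KT} P. Kosenko and G. Tiozzo, Singularity of harmonic measure for finitely supported random walks, arXiv:2609.19115.

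\bibitem[L]{L} F. Ledrappier, Ergodic properties of Brownian motion on covers of compact negatively-curved manifolds, {\it Bol. Soc. Brasil. Mat.} {\bf 19} (1988), 115--140.

\bibitem[M]{M} F. Mouton, Comportement asymptotique des fonctions harmoniques en courbure n\'egative, {\it Comment. Math. Helv.} {\bf 70} (1995), 475--505.

\bibitem[S]{S} D. Sullivan, The Dirichlet problem at infinity for a negatively curved manifold, {\it J. Differential Geom.} {\bf 18} (1983), 723--732.

\end{thebibliography}

\end{document}
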